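\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcounter{bean}
\newenvironment{letterlist}{\begin{list}{\rm ({\alph{bean}})}
      {\usecounter{bean}\setlength{\rightmargin}{\leftmargin}}}
      {\end{list}}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}_{2}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Sharp exponents for $2$-primary Moore spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barratt's exponent conjecture predicts that for $r\geq 2$ and $n\geq 4$ the
homotopy groups of the Moore space $P^{n}(2^{r})$ are annihilated by $2^{r+1}$.
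This was known for $r\geq 6$. We prove it for all $r\geq 2$, in the strong form
that the $2^{r+1}$-power map on $\Omega^{2}P^{n}(2^{r})$ is null homotopic.
The bound is best possible.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

For a prime $p$, let $P^{n}(p^{r})$ be the cofiber of the degree $p^{r}$ map on
$S^{n-1}$. Barratt conjectured that if the identity map of a double suspension
$Y$ has order $p^{r}$ then $p^{r+1}$ annihilates $\pi_{\ast}(Y)$. The strong
form of the conjecture asks that the $p^{r+1}$-power map on $\Omega^{2}Y$ be
null homotopic; see~\cite{Ba,GW}. The basic case is $Y=P^{n}(p^{r})$ with
$n\geq 4$ and $p^{r}\neq 2$. For odd $p$ this was settled by
Neisendorfer~\cite{N1}, building on the decompositions of Cohen, Moore, and
Neisendorfer~\cite{CMN1,CMN2}. For $p=2$ and $r\geq 2$, Cohen~\cite{C2} gave a
decomposition of $\Omega P^{n}(2^{r})$ and found elements of order $2^{r+1}$.
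Theriault~\cite{T1} then proved that $2^{r+1}\cdot\pi_{\ast}(P^{n}(2^{r}))=0$
when $r\geq 6$, and obtained weaker bounds for $2\leq r\leq 5$. We settle the
remaining cases, by an argument which treats all $r\geq 2$ at once.

\begin{theorem}
   \label{main}
   Let $r\geq 2$ and $n\geq 4$. The $2^{r+1}$-power map on
   $\Omega^{2}P^{n}(2^{r})$ is null homotopic, and $\pi_{\ast}(P^{n}(2^{r}))$
   contains an element of order $2^{r+1}$.
\end{theorem}

Thus the homotopy exponent of $P^{n}(4)$ is exactly $8$, that of $P^{n}(8)$ is
exactly $16$, and so on. The second assertion of the theorem is Cohen's, and we
include a short proof for completeness. Two loops are needed in the first
assertion, since no power map on $\Omega P^{n}(2^{r})$ is null
homotopic~\cite[Theorem 3.10]{CMN2}. The Hilton--Milnor theorem extends the
result to wedges, and so to Moore spaces of finite abelian $2$-groups having no
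summand of order~$2$.

\begin{corollary}
   \label{wedges}
   Let $Y$ be a finite wedge of spaces $P^{n_{j}}(2^{r_{j}})$ with $n_{j}\geq 4$
   and $r_{j}\geq 2$, and let $r$ be the largest $r_{j}$. Then the
   $2^{r+1}$-power map on $\Omega^{2}Y$ is null homotopic, and the homotopy
   exponent of $Y$ is exactly $2^{r+1}$.
\end{corollary}

We make no claim for $r=1$, where smash products of Moore spaces do not split,
or for $n=3$, where the Moore space is not a double suspension.

The approach has parallels in Theriault's construction of $2$-primary Anick
fibrations~\cite{T2}, which builds on~\cite{GT}. Two devices are used there. The
first, going back to Richter~\cite{R}, is to compare Hopf invariants with the
reduced diagonal, which is null homotopic after looping. The second is to extend
a map over a filtration one stage at a time, controlling the obstructions by
mod-$2^{r}$ Samelson products and introducing an extra factor of $2$ to remove
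those which survive. Both have analogues in our study of the $2^{r}$-power map on the James
construction $J(X)\simeq\Omega P^{m+1}(2^{r})$, where $X=P^{m}(2^{r})$. The
difficulty is that an obstruction can survive at each filtration which is a
power of $2$, whereas only one factor of $2$ is available.

The main preliminary result confines the obstruction at each such filtration to
a single Moore space.

\begin{theorem}
   \label{Samelson}
   Let $r\geq 2$, $m\geq 3$, and $X=P^{m}(2^{r})$. There is a finite type wedge
   $A$ of Moore spaces $P^{a}(2^{r})$ with $a>m$, a multiplicative map
   $\iota\colon J(A)\lra J(X)$, and for each $k=2^{s}\geq 4$ a map
   $\tau_{k}\colon P^{km-1}(2^{r})\lra J(X)$, such that:
   \begin{letterlist}
      \item $\iota$ has a left homotopy inverse;
      \item if $k\geq 3$ is not a power of $2$, then every $k$-fold Samelson
            product $X^{\wedge k}\lra J(X)$ of the inclusion of $X$ lifts
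            through $\iota$;
      \item if $k=2^{s}\geq 4$, then every such Samelson product is the sum of
            a map which lifts through $\iota$ and a map which factors through
            $\tau_{k}$.
   \end{letterlist}
\end{theorem}

Part~(a) is a form of Cohen's splitting, and its proof is modelled
on~\cite{CMN1,CMN2}. Part~(c) turns the obstruction into a linear functional on
homology. The Bockstein of $\tau_{k}$ is divisible in homology by $2$ but not
by~$4$. From this we deduce that, modulo functionals coming from the reduced
diagonal, the obstruction is divisible by $2^{r-1}$. Such terms have order at
most~$2$ and trivial Samelson square, so one factor of $2$ removes all of them
together. The outcome is that $2^{r+1}$ times any homotopy class lifts through
$\iota$, and Theorem~\ref{main} follows by induction.

To organize the argument we use Cohen's combinatorial description of maps out of
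$J(X)$~\cite{C3}, together with Wu's shuffle relations~\cite{W}, which express
the reduced diagonal in those terms. The closest earlier use of this description
is by Cohen, Mikhailov, and Wu~\cite{CMW}. For $p>3$ and $r>1$ they combined it
with lifts of Samelson products to a retract of $\Omega P^{2n+1}(p^{r})$ in order
to study the $p^{r+1}$-power map.

Section~\ref{sec:moore} records some properties of Moore spaces.
Theorem~\ref{Samelson} is proved in Sections~\ref{sec:lie}
and~\ref{sec:samelson}, and the maps out of $J(X)$ that we need are constructed
in Section~\ref{sec:james}. In Section~\ref{sec:proof} we derive
Theorem~\ref{main} from three statements, whose proofs are given in
Section~\ref{sec:deferred}.

\section{Wedges of Moore spaces}
\label{sec:moore}

From now on spaces and maps are localized at $2$. Fix $r\geq 2$, and write
$q=2^{r}$ and $P^{a}=P^{a}(q)$. Let $i\colon S^{a-1}\lra P^{a}$ be the inclusion
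and $\kappa\colon P^{a}\lra S^{a}$ the pinch map. Homology has $\Z/q$
coefficients unless otherwise stated, and $d$ is the Bockstein. So
$\wt{H}_{\ast}(P^{a})$ is free on a \emph{top class} of degree $a$ and its
Bockstein, the \emph{bottom class}.

A \emph{Moore wedge} is a space homotopy equivalent to a finite type wedge of
spaces $P^{a}$ with $a\geq 3$. Its homology is a free $\Z/q$-module. Its mod-$2$
homology is obtained by reduction, and so inherits the operator $d$.

\begin{lemma}
   \label{moorefacts}
   The following hold:
   \begin{letterlist}
      \item the identity map of $P^{a}$ has order $q$ if $a\geq 4$, and
            $P^{a}\wedge P^{b}\simeq P^{a+b}\vee P^{a+b-1}$ if $a,b\geq 3$;
      \item if $Z$ is a Moore wedge and $a\geq 4$, then each class in
            $H_{a}(Z)$ is the image of the top class under a map
            $P^{a}\lra Z$, and each homomorphism
            $H_{a-1}(Z)\lra H_{a-1}(P^{a})$ is induced by a map $Z\lra P^{a}$;
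      \item a map of Moore wedges has a right homotopy inverse if it is onto in
            mod-$2$ homology, and a left homotopy inverse if it is injective in
            mod-$2$ homology;
      \item if $Z$ is a finite type wedge of spaces $P^{a}(2^{s})$ with
            $a\geq c\geq 3$ and $2\leq s\leq r$, then $\Omega\Sigma Z$ is a weak
            product of spaces $\Omega P^{a+1}(2^{s})$ with $a$ and $s$ subject
            to the same bounds.
   \end{letterlist}
\end{lemma}

\begin{proof}
The first statement in~(a) is standard~\cite{N2}. The second follows since
$P^{a}\wedge P^{b}$ is the cofiber of $q$ times the identity on $P^{a+b-1}$. The
same reasoning splits $P^{a}(2^{s})\wedge P^{b}(2^{t})$ into two mod-$2^{s}$
Moore spaces when $2\leq s\leq t$. For~(b), use multiples of identity maps and of
the maps $i\circ\kappa$ on the wedge summands.

For~(c), the reduced mod-$2$ homology of a Moore wedge is a free module over
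$\F[d]/(d^{2})$, with one generator for each summand. Let $f\colon Z\lra Z'$ be
the map. If $f_{\ast}$ is onto, choose summands of $Z$ whose generators map to a
basis modulo the image of $d$. The restriction of $f$ to their wedge is a
homology isomorphism, and so a homotopy equivalence. If $f_{\ast}$ is injective
then it is injective modulo the image of $d$, since in a free module
$\mathrm{coker}\,d\cong\mathrm{im}\,d$. Completing a basis gives a subwedge $Z''$
of $Z'$ for which $Z\vee Z''\lra Z'$ is a homotopy equivalence.

For~(d), the Hilton--Milnor theorem decomposes $\Omega\Sigma Z$ into loop
suspensions of the summands of $Z$ and of smash products of two or more summands.
These smash products are wedges of the same kind as $Z$ with $c$ replaced by
$2c-1$, so we may iterate.
\end{proof}

We also need to know which maps to a Moore space are invisible in homology.
Suppose that $n\geq 8$. Let $\wt{\eta}\colon S^{n}\lra P^{n-1}$ be a coextension
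of $\eta$, and let $\overline{\eta}\colon P^{n}\lra S^{n-2}$ be an extension
of~$\eta$. Both have order $2$, because the stable Toda brackets
$\langle q,\eta,2\rangle$ and $\langle 2,\eta,q\rangle$ consist of
$(q/2)\eta^{2}=0$.

\begin{lemma}
   \label{invisible}
   Let $Z$ be an $n$-dimensional Moore wedge with exactly one summand $P^{n}$,
   and let $\kappa\colon Z\lra S^{n}$ be the pinch onto its top cell. If
   $e\colon Z\lra P^{n-1}$ is zero on $H_{n-2}(\ )$, then
   \[e\simeq\epsilon\cdot\wt{\eta}\circ\kappa+i\circ e'\]
   where $\epsilon\in\{0,1\}$, and $e'\colon Z\lra S^{n-2}$ is zero in reduced
   homology and satisfies $2e'\simeq\ast$.
\end{lemma}

\begin{proof}
We are in the stable range. The cofibrations defining the Moore spaces show that
$[P^{a},P^{n-1}]$ is zero for $a<n-2$, and is generated by
\[i\kappa\quad (a=n-2),\qquad 1,\ i\eta\kappa\quad (a=n-1),\qquad
  i\overline{\eta},\ i\eta^{2}\kappa,\ \wt{\eta}\kappa\quad (a=n).\]
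The maps $i\kappa$ and $1$ have order $q$, and their nonzero multiples are
nonzero on $H_{n-2}(\ )$. The other generators are zero in homology and are of
the asserted form.
\end{proof}

\section{A subalgebra of the free Lie algebra on two generators}
\label{sec:lie}

In this section we work over $\F$. Let $M$ be the free nonassociative algebra on
$u$ and $v$, with its product written as a bracket. A monomial has \emph{weight}
$k$ and \emph{depth} $l$ if it has $k$ letters, $l$ of which are $u$. A subscript
on a vector space refers to weight. Let $I$ be the ideal generated by the
elements
\begin{equation}
  \label{relations}
  [a,b]+[b,a],\qquad [[a,b],c]+[[b,c],a]+[[c,a],b],
\end{equation}
and let $\wt{L}=M/I$. Imposing $[a,a]=0$ as well gives the free Lie algebra $L$,
whose enveloping algebra is the tensor algebra $T=T(u,v)$. Each of these algebras
has a derivation $d$ with $dv=u$, $du=0$, and $d^{2}=0$. It preserves weight and
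raises depth by one.

Put $x_{j}=\ad(v)^{j-1}(u)$ for $j\geq 1$, and $t_{s}=x_{2^{s}}$ for $s\geq 0$.
The depth zero part of $L$ is spanned by $v$, and the depth one part has the
$x_{j}$ as a basis. Let $\fb\subseteq L$ be spanned by the elements of depth at
least two and the $x_{j}$ for which $j$ is not a power of $2$. Then $\fb$ is a
subalgebra which is preserved by $d$, it lies in weights at least $3$, and a
complement to it has basis $v,t_{0},t_{1},\ldots\,$.

\begin{proposition}
   \label{generators}
   There are elements $y_{\nu}\in\fb$, homogeneous in weight and depth, such that
   the $y_{\nu}$ and $dy_{\nu}$ together freely generate $\fb$. Moreover,
   $t_{s}^{2}\notin U\fb$ for each $s$.
\end{proposition}

\begin{proof}
By the Shirshov--Witt theorem $\fb$ is free, so any homogeneous lift of a basis
of $Q=\fb/[\fb,\fb]$ generates it freely. For the first assertion it therefore
suffices to show that $(Q,d)$ is acyclic.

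Let $L^{+}$ be the part of $L$ of positive depth. Then $\fb$ is an ideal in
$L^{+}$, the quotient is abelian with basis $\{t_{s}\}$, and
$dL^{+}\subseteq\fb$. By the Poincar\'{e}--Birkhoff--Witt theorem, $T$ is a free
left $U\fb$-module, and $C=T/\fb T$ has a basis of elements $fv^{j}$ with $f$ a
monomial in $\F[t_{0},t_{1},\ldots]$. In particular $t_{s}^{2}$ is nonzero
in~$C$, which gives the second assertion.

Induction on $j$, using $vx_{l}=x_{l+1}+x_{l}v$, gives
$d(v^{j})=\sum_{l=1}^{j}\binom{j}{l}x_{l}v^{j-l}$ in~$T$. So in $C$ we have
\[d(fv^{j})=\sum_{s}\binom{j}{2^{s}}ft_{s}v^{j-2^{s}}.\]
Modulo $2$, the coefficient $\binom{j}{2^{s}}$ is the $s^{th}$ binary digit of
$j$. Hence $C$ is the Koszul complex
$\bigotimes_{s}\F[t_{s}]\otimes\Lambda(v^{2^{s}})$ with $d(v^{2^{s}})=t_{s}$, and
it is acyclic in positive weights.

Fix $k>0$. Filtering $T$ by the subcomplexes $(U\fb)_{\geq w}\cdot T$ gives a
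finite filtration of $T_{k}$ with quotients $(U\fb)_{w}\otimes C_{k-w}$. These
are acyclic for $w<k$. As $T_{k}=(T_{1})^{\otimes k}$ is acyclic, so is
$(U\fb)_{k}$. Next, powers of the augmentation ideal filter $(U\fb)_{k}$ with
quotients $(Q^{\otimes j})_{k}$. By induction on $k$ these are acyclic for
$j\geq 2$. Therefore $Q_{k}$ is acyclic.
\end{proof}

Samelson products satisfy the relations~(\ref{relations}) but not the relation
$[a,a]=0$, so we must pass from $L$ to $\wt{L}$. Choose homogeneous lifts
$\widehat{y}_{\nu}\in M$ of the $y_{\nu}$. Let $\wt{\fb}$ be the subalgebra of
$\wt{L}$ generated by the images of the $\widehat{y}_{\nu}$ and
$d\widehat{y}_{\nu}$. It maps onto $\fb$.

\begin{lemma}
   \label{span}
   In $\wt{L}$ we have $dt_{s}=[t_{s-1},t_{s-1}]$ for $s\geq 1$. If $k\geq 3$ is
   not a power of $2$ then $\wt{L}_{k}=\wt{\fb}_{k}$. If $k=2^{s}\geq 4$ then
   $\wt{L}_{k}$ is spanned by $\wt{\fb}_{k}$, $t_{s}$, and $dt_{s}$.
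\end{lemma}

\begin{proof}
By~(\ref{relations}), an element $[a,a]$ of $\wt{L}$ is central and is annihilated
by every derivation. The map $a\mapsto[a,a]$ is additive, its image is the kernel
of $\wt{L}\lra L$, and it vanishes on that kernel.

The square of a derivation is a derivation in characteristic $2$, so
$\delta_{s}=\ad(v)^{2^{s}}$ is a derivation. Note that
$t_{s+1}=\delta_{s}t_{s}$. We claim that $[d,\delta_{s}]=\ad(t_{s})$. This is
clear for $s=0$, and inductively
\[[d,\delta_{s+1}]=\ad(t_{s})\delta_{s}+\delta_{s}\ad(t_{s})
   =\ad(\delta_{s}t_{s})=\ad(t_{s+1}).\]
Thus $dt_{s+1}=[t_{s},t_{s}]+\delta_{s}dt_{s}$. The last term is zero, since
$dt_{0}=0$ and, by induction, $dt_{s}$ has the form $[a,a]$ for $s\geq 1$.

Now let $k\geq 3$. Modulo $\wt{\fb}_{k}$, and $t_{s}$ if $k=2^{s}$, an element of
$\wt{L}_{k}$ is either zero or $[a,a]$ for some $a$ of weight $k/2\geq 2$. As
$[a,a]$ depends additively on the image of $a$ in $L$, it lies in
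$\wt{\fb}_{k}$, apart from a multiple of $[t_{s-1},t_{s-1}]=dt_{s}$ when
$k=2^{s}$.
\end{proof}

\section{Samelson products and the proof of Theorem~\ref{Samelson}}
\label{sec:samelson}

Fix $m\geq 3$. Let $X=P^{m}$, let $G=J(X)\simeq\Omega P^{m+1}$, and let
$E\colon X\lra G$ be the inclusion. Since $G$ is a monoid, any map
$f\colon Z\lra G$ has a multiplicative extension $\overline{f}\colon J(Z)\lra G$.
If $Z$ is a suspension then $[Z,G]$ is abelian and we write it additively. By
Lemma~\ref{moorefacts}~(a), each $X^{\wedge k}$ is a Moore wedge and
$q\cdot[X^{\wedge k},G]=0$. For $k=1$ this uses $[X,G]=[P^{m+1},P^{m+1}]$.

Let $v$ and $u=dv$ be the top and bottom classes of $X$. The Bott--Samelson
theorem identifies $\cH=H_{\ast}(G)$ with the tensor algebra over $\Z/q$ on the
primitive classes $u$ and $v$. Its reduction mod $2$ is $T$. We identify
$\wt{H}_{\ast}(X^{\wedge k})$ with the weight $k$ part of $\cH$. A class of weight
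$k$ and depth $l$ has degree $km-l$.

We collect all the iterated Samelson products into one map for each weight. Put
$B_{1}=X$ and $W_{1}=E$. For $k\geq 2$, put
\[B_{k}=\bigvee_{0<j<k}B_{j}\wedge B_{k-j},\]
and let $W_{k}\colon B_{k}\lra G$ be the wedge sum of the Samelson products
$\langle W_{j},W_{k-j}\rangle$. So $B_{k}$ has one summand $X^{\wedge k}$ for each
bracketing of $k$ letters. Its reduced homology is the weight $k$ part of the
free nonassociative $\Z/q$-algebra on $u$ and $v$, and reduces mod $2$ to
$M_{k}$. The map $(W_{k})_{\ast}$ sends a monomial to the corresponding iterated
graded commutator.

\begin{lemma}
   \label{relmap}
   For $k\geq 2$ there is a Moore wedge $R_{k}$ and a map
   $\lambda_{k}\colon R_{k}\lra B_{k}$ such that
   $W_{k}\circ\lambda_{k}\simeq\ast$ and the image of $\lambda_{k}$ in reduced
   mod-$2$ homology is $I_{k}$.
\end{lemma}

\begin{proof}
Samelson products of maps defined on suspensions are bilinear, and satisfy the
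two identities~(\ref{relations}) once the smash factors in each term are permuted
into a common order. Take one summand $X^{\wedge k}$ of $R_{k}$ for each
bracketing of $k$ letters with a marked sub-bracket of the form $[a,b]$ or
$[[a,b],c]$. Map it to $B_{k}$ by the sum of the two or three maps given by the
terms of the relevant identity. Each is a permutation of smash factors followed
by the inclusion of a summand. The composite with $W_{k}$ is null homotopic, and
in mod-$2$ homology the images span $I_{k}$.
\end{proof}

We now define the spaces and maps in Theorem~\ref{Samelson}. Suppose that
$y_{\nu}$ has weight $k_{\nu}$ and degree $a_{\nu}$. Then
$a_{\nu}\geq 3(m-1)>m$. By Lemma~\ref{moorefacts}~(b) there is a map
$P^{a_{\nu}}\lra B_{k_{\nu}}$ which sends the top class to $\widehat{y}_{\nu}$
mod~$2$. Let $A=\bigvee_{\nu}P^{a_{\nu}}$. Composing with the maps $W_{k_{\nu}}$
gives a map $A\lra G$, and we let
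\[\iota\colon J(A)\lra G\]
be its multiplicative extension. For $k=2^{s}\geq 4$, choose a map
$\widehat{\tau}_{k}\colon P^{km-1}\lra B_{k}$ which sends the top class to the
monomial $x_{k}$, and put $\tau_{k}=W_{k}\circ\widehat{\tau}_{k}$.

\begin{proof}[Proof of Theorem~\ref{Samelson}]
By Proposition~\ref{generators}, in mod-$2$ homology $\iota$ is the inclusion of
$U\fb$ in $T$. The James splitting shows that $\Sigma J(A)$ and $\Sigma G$ are
Moore wedges, so by Lemma~\ref{moorefacts}~(c) the map $\Sigma\iota$ has a left
homotopy inverse. Compose this with the evaluation $\Sigma J(A)\lra\Sigma A$ and
take the adjoint. The result is a map
\[\rho\colon G\lra\Omega\Sigma A\simeq J(A)\]
with $\rho\circ\iota\simeq 1$. This proves~(a).

Let $k\geq 3$. For each iterated bracket in the indices $\nu$ which has total
weight~$k$, the corresponding smash product of the spaces $P^{a_{\nu}}$ maps to
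$B_{k}$. Let $C_{k}\lra B_{k}$ be the wedge sum of these maps, brackets of length
one included. Its composite with $W_{k}$ lifts through $\iota$, since $\iota$ is
multiplicative. The image of its mod-$2$ homology in $M_{k}/I_{k}$ is
$\wt{\fb}_{k}$. By Lemmas~\ref{span} and~\ref{relmap}, the wedge sum
\[R_{k}\vee C_{k}\vee P^{km-1}\lra B_{k}\]
is onto in mod-$2$ homology. Here the last summand is mapped by
$\widehat{\tau}_{k}$, and is omitted unless $k$ is a power of $2$. By
Lemma~\ref{moorefacts}~(c) there is a right homotopy inverse. Since
$W_{k}\circ\lambda_{k}\simeq\ast$, we obtain
\begin{equation}
  \label{Wk}
  W_{k}\simeq\iota\circ\alpha_{k}+\tau_{k}\circ\varphi_{k}
\end{equation}
for some maps $\alpha_{k}\colon B_{k}\lra J(A)$ and
$\varphi_{k}\colon B_{k}\lra P^{km-1}$, where the second term is omitted unless
$k$ is a power of $2$. This proves~(b) and~(c).
\end{proof}

Let $\cH^{A}$ be the image of $\iota_{\ast}$. It is a direct summand of $\cH$, and
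its reduction mod $2$ is $U\fb$. The next lemma is the source of the factor of
$2$ in Theorem~\ref{main}.

\begin{lemma}
   \label{divisible}
   The following hold:
   \begin{letterlist}
      \item if $z\in H_{km-2}(B_{k})$ then $(q/2)(W_{k})_{\ast}(z)\in\cH^{A}$;
      \item if $k=2^{s}\geq 4$, $b$ is the bottom class of $P^{km-1}$, and
            $c\in\Z/q$ satisfies $c\cdot(\tau_{k})_{\ast}(b)\in\cH^{A}$, then
            $2c=0$.
   \end{letterlist}
\end{lemma}

\begin{proof}
In~(a), $(W_{k})_{\ast}(z)$ reduces mod $2$ to an element of $L$ of depth two,
which lies in $\fb$. So $(W_{k})_{\ast}(z)\in\cH^{A}+2\cH$, and the assertion
follows.

For~(b), we have $(\widehat{\tau}_{k})_{\ast}(b)=dx_{k}$. By Lemmas~\ref{span}
and~\ref{relmap}, in $H_{km-2}(B_{k})$ there is an equation
\[dx_{k}=[x_{k/2},x_{k/2}]+(\lambda_{k})_{\ast}(w)+2z\]
for some $w$ and $z$. The degree $km/2-1$ of $x_{k/2}$ is odd, so applying
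$(W_{k})_{\ast}$ gives
\[(\tau_{k})_{\ast}(b)=2\sigma,\qquad\sigma=x_{k/2}^{2}+(W_{k})_{\ast}(z).\]
The reduction of $\sigma$ differs from $t_{s-1}^{2}$ by an element of $\fb$, so
by Proposition~\ref{generators} it is not in $U\fb$. Hence $\sigma$ has order $q$
in the free $\Z/q$-module $\cH/\cH^{A}$. Therefore $2c\sigma\in\cH^{A}$ implies
$2c=0$.
\end{proof}

\section{The James filtration and the reduced diagonal}
\label{sec:james}

This section adapts constructions of Cohen~\cite{C3} and Wu~\cite{W}. For any
connected complex $Z$, the James splitting~\cite{J1} implies that the quotient
map from the Cartesian power induces a monomorphism
\begin{equation}
  \label{mono}
  [J_{N}(Z),G]\lra[Z^{N},G].
\end{equation}
Fix $N\geq 2$ and write $J_{k}=J_{k}(X)$. For a nonempty subset $S$ of
$\{1,\ldots,N\}$, let $\pi_{S}\colon X^{N}\lra X^{\wedge|S|}$ be the projection.
Since $X$ is a suspension, its reduced diagonal is null homotopic. So a map
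\[X^{N}\lra X^{\wedge k},\qquad
  (z_{1},\ldots,z_{N})\mapsto z_{j_{1}}\wedge\cdots\wedge z_{j_{k}},\]
is null homotopic if an index is repeated. Otherwise it is some $\pi_{S}$ followed
by a permutation.

Let $\cL_{k}$ be the subgroup of $[X^{\wedge k},G]$ consisting of the maps which
factor through $W_{k}$. It is closed under precomposition with self-maps of
$X^{\wedge k}$, and $\langle\cL_{j},\cL_{k}\rangle\subseteq\cL_{j+k}$. Let $\cG$ be
the subgroup of $[J_{N},G]$ consisting of the maps whose image in $[X^{N},G]$ is a
product of maps $f\circ\pi_{S}$ with $f\in\cL_{|S|}$. The inclusion of $J_{N}$
belongs to $\cG$.

Let $k\leq N$, and suppose that $g\in\cG$ is null homotopic on $J_{k-1}$. By the
James splitting, the restriction of $g$ to $J_{k}$ factors through a unique class
$f\in[X^{\wedge k},G]$. We say that $g$ has \emph{filtration $k$} and
\emph{leading term} $f$, allowing $f=0$. Leading terms add under multiplication,
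and $f=0$ exactly when $g$ is null homotopic on $J_{k}$.

\begin{lemma}
   \label{leading}
   The leading term of an element of $\cG$ of filtration $k$ lies in $\cL_{k}$.
\end{lemma}

\begin{proof}
The commutator of $f\circ\pi_{S}$ and $f'\circ\pi_{S'}$ is trivial if $S$ meets
$S'$. Otherwise it is $f''\circ\pi_{S\cup S'}$, where $f''$ is
$\langle f,f'\rangle$ precomposed with a permutation. By collecting terms, the
restriction of $g$ to $X^{k}$ can be written as a product of maps
$f_{S}\circ\pi_{S}$, one for each nonempty $S\subseteq\{1,\ldots,k\}$, with
$f_{S}\in\cL_{|S|}$. If $S$ is minimal with $f_{S}\neq 0$, then $g$ is essential on
the subproduct $X^{S}$. As $g$ is null homotopic on $J_{k-1}$, it follows that
$f_{S}=0$ for all proper subsets $S$. The remaining $f_{S}$ is the leading term.
\end{proof}

There are two ways to produce elements of $\cG$ with a given leading term. Let
$h_{k}\colon J(Z)\lra J(Z^{\wedge k})$ be the James--Hopf invariant. It sends a
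word $z_{1}\cdots z_{N}$ to the lexicographically ordered product of the
$z_{j_{1}}\wedge\cdots\wedge z_{j_{k}}$ with $j_{1}<\cdots<j_{k}$. For
$f\in\cL_{k}$, let $\gamma(f)$ be the restriction of $\overline{f}\circ h_{k}$ to
$J_{N}$. On $X^{N}$ this is the product of the $f\circ\pi_{S}$ with $|S|=k$. So
$\gamma(f)\in\cG$ has filtration $k$ and leading term $f$.

The second way uses the reduced diagonal $\overline{\Delta}$. Define
$\mu\colon J(Z)\wedge J(Z')\lra J(Z\wedge Z')$ by sending
$(z_{1}\cdots z_{a})\wedge(z'_{1}\cdots z'_{b})$ to the lexicographically ordered
product of all the $z_{j}\wedge z'_{l}$. For $f\in\cL_{k}$ and $0<j<k$, let
$\theta_{j}(f)$ be the composite
\[J_{N}\xrightarrow{\ \overline{\Delta}\ }J_{N}\wedge J_{N}
  \xrightarrow{\ h_{j}\wedge h_{k-j}\ }J(X^{\wedge j})\wedge J(X^{\wedge(k-j)})
  \xrightarrow{\ \mu\ }J(X^{\wedge k})\xrightarrow{\ \overline{f}\ }G.\]
Let $\Delta_{j}$ be the self-map of $X^{\wedge k}$ which is the sum, over all
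$j$-element subsets $S$ of $\{1,\ldots,k\}$, of the permutation that lists the
coordinates in $S$ first and the others afterwards, each in their original order.
Then $(\Delta_{j})_{\ast}$ is the component of the coproduct of $\cH$ which maps
weight $k$ to weights $(j,k-j)$.

\begin{lemma}
   \label{shuffle}
   The map $\theta_{j}(f)$ belongs to $\cG$, and has filtration $k$ and leading
   term $f\circ\Delta_{j}$. It annihilates primitive homology classes, and its
   composite with any map $\Sigma K\lra J_{N}$ is null homotopic.
\end{lemma}

\begin{proof}
On $X^{N}$, the map $\theta_{j}(f)$ is a product of the maps
$f\circ(\pi_{S}\wedge\pi_{S'})\circ\overline{\Delta}$ with $|S|=j$ and $|S'|=k-j$.
Those for which $S$ meets $S'$ are null homotopic. So $\theta_{j}(f)\in\cG$, no
terms remain on $X^{k-1}$, and the terms remaining on $X^{k}$ add up to
$f\circ\Delta_{j}$. By~(\ref{mono}) this proves the first assertion. The second
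holds because $\theta_{j}(f)$ factors through $\overline{\Delta}$.
\end{proof}

The converse we need is that, in depth two, the maps $\Delta_{j}$ account for
everything that vanishes on primitives, even after reducing the coefficients.

\begin{lemma}
   \label{functional}
   Let $k=2^{s}\geq 4$ and $V=H_{km-2}(X^{\wedge k})$. Suppose that
   $c\colon V\lra\Z/q$ is a homomorphism with $2c(z)=0$ whenever $z$ is primitive
   in $\cH$. Then there are homomorphisms $c_{j},c'\colon V\lra\Z/q$ such that
   \[c=\sum_{0<j<k}c_{j}\circ(\Delta_{j})_{\ast}+(q/2)c'.\]
\end{lemma}

\begin{proof}
Let $\Delta\colon V\lra\bigoplus_{j}V$ have components $(\Delta_{j})_{\ast}$. The
kernel of $\Delta$ mod $2$ consists of the primitives in $T$ of weight $k$ and
depth two. The primitives in $T$ form the free restricted Lie algebra on $u$ and
$v$, which is spanned by the powers $y^{2^{l}}$ of homogeneous elements $y\in L$.
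So this kernel is spanned by elements of $L$ and by $t_{s-1}^{2}$. All of these are
reductions of primitives in $\cH$: iterated graded commutators are primitive, and
$x_{k/2}^{2}$ is primitive since $x_{k/2}$ has odd degree.

Thus $V=V'\oplus V''$, where $V'$ and $V''$ are free, $\Delta$ is zero on $V'$, and
$\Delta$ is injective mod $2$ on $V''$. Then $\Delta$ is a split monomorphism on
$V''$, so we can choose the $c_{j}$ to make
$\sum c_{j}\circ(\Delta_{j})_{\ast}$ agree with $c$ on $V''$. The difference is
zero on $V''$ and equals $c$ on $V'$, so it is annihilated by $2$. As $V$ is free,
it is divisible by $q/2$.
\end{proof}

\section{The $2^{r+1}$-power map on $\Omega^{2}P^{m+1}$}
\label{sec:proof}

We now prove Theorem~\ref{main}, postponing the proofs of
Propositions~\ref{obstruction} and~\ref{realize} and of Lemma~\ref{lower}.

Call $g\in\cG$ \emph{admissible} if $g_{\ast}(z)\in\cH^{A}$ for every primitive
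$z\in H_{\ast}(J_{N})$ which is homogeneous in weight and has depth two. Call $g$
\emph{negligible} if it is admissible and, for each finite complex $K$ and each
map $x\colon\Sigma K\lra J_{N}$, the class $2(g\circ x)$ lifts through $\iota$. For
primitive $z$ we have
\[(gg')_{\ast}(z)=g_{\ast}(z)+g'_{\ast}(z),\qquad
  (gg')\circ x\simeq g\circ x+g'\circ x.\]
So the admissible elements form a subgroup of $\cG$, and so do the negligible
elements.

For $2\leq k\leq N$, consider the following four types of element $f\in\cL_{k}$:
\begin{enumerate}
   \item[(I)] $f$ lifts through $\iota$;
   \item[(II)] $f=f'\circ\Delta_{j}$, where $f'\in\cL_{k}$ and $0<j<k$;
   \item[(III)] $f=(q/2)f'$, where $f'\in\cL_{k}$;
   \item[(IV)] $k=2^{s}\geq 4$ and $f=\tau_{k}\circ e$, where
         $e\colon X^{\wedge k}\lra P^{km-1}$ is zero on $H_{km-2}(\ )$.
\end{enumerate}

\begin{proposition}
   \label{obstruction}
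   If $k\geq 3$, the leading term of an admissible element of filtration $k$ is a
   sum of elements of types {\rm (I)} to {\rm (IV)}.
\end{proposition}

\begin{proposition}
   \label{realize}
   Each element of $\cL_{k}$ of one of the four types is the leading term of a
   negligible element of filtration $k$.
\end{proposition}

These two propositions let us climb the James filtration.

\begin{proposition}
   \label{lift}
   For each finite complex $K$ and each $x\in[\Sigma K,G]$, the class $2q\cdot x$
   lifts through $\iota$.
\end{proposition}

\begin{proof}
Choose $N\geq 2$ so that $x$ factors through $J_{N}$, and let $g_{2}\in\cG$ be the
$q^{th}$ power of the inclusion $J_{N}\lra G$. It suffices to show that $g_{2}$ is
negligible.

The map $g_{2}$ multiplies primitives by $q$, so it is admissible. It has
filtration $2$ since $qE\simeq\ast$. In $[X^{2},G]$, the classes
$E\circ\pi_{\{1\}}$ and $E\circ\pi_{\{2\}}$ have trivial $q^{th}$ powers and commute
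with their commutator. So the leading term of $g_{2}$ is
$\pm\binom{q}{2}W_{2}$, which has type~(III).

Suppose that $2\leq k\leq N$ and that we have an admissible element $g_{k}$ of
filtration $k$. Its leading term is a sum of elements of the four types, by the
previous paragraph if $k=2$ and by Proposition~\ref{obstruction} if $k\geq 3$. By
Proposition~\ref{realize} there is a negligible element $\omega_{k}$ of filtration
$k$ with the same leading term. Then $g_{k+1}=g_{k}\omega_{k}^{-1}$ is admissible
and is null homotopic on $J_{k}$. At the last step $g_{N+1}$ is trivial. Hence
$g_{2}=\omega_{N}\cdots\omega_{3}\omega_{2}$ is negligible.
\end{proof}

For the lower bound we use the following lemma.

\begin{lemma}
   \label{lower}
   If $c>7$ is odd then $\pi_{2c}(P^{c+1})$ contains an element of order at
   least~$2q$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a finite complex $K$. We show by downward induction on $m\geq 3$ that
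$2q\cdot[\Sigma K,\Omega P^{m+1}]=0$. For large $m$ the group is zero by
connectivity. Assume the statement for all $a>m$. By
Lemma~\ref{moorefacts}~(d), $J(A)$ is a weak product of spaces $\Omega P^{a+1}$
with $a>m$, so $2q$ annihilates $[\Sigma K,J(A)]$. Let $x\in[\Sigma K,G]$. By
Proposition~\ref{lift}, $2q\cdot x=\iota\circ y$ for some $y$. Applying the left
homotopy inverse $\rho$ of $\iota$ gives
\[y=\rho\circ(2q\cdot x)=2q\cdot(\rho\circ x)=0.\]
So $2q\cdot x=0$, which completes the induction.

It follows that the $2q$-power map on $\Omega^{2}P^{m+1}$ is null homotopic on each
finite subcomplex. This space has finite type and finite homotopy groups, so there
are no essential phantom maps into it. Hence the $2q$-power map is null homotopic.

Finally, $x_{3}$ and $x_{5}$ are indecomposable in $\fb$, since they have depth
one. So $A$ has at least two summands $P^{a}$ and $P^{b}$, and $a,b\geq 6$. By the
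Hilton--Milnor theorem, $\Omega\Sigma(P^{a}\wedge P^{b})$ is a retract of $J(A)$,
and therefore of $G$. Thus $\Omega P^{c+1}$ is a retract of $G$ for both $c=a+b$
and $c=a+b-1$. One of these is odd, so Lemma~\ref{lower} gives an element of order
$2q$ in $\pi_{\ast}(P^{m+1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{wedges}]
By Lemma~\ref{moorefacts}~(d), $\Omega Y$ is a weak product of spaces
$\Omega P^{n}(2^{s})$ with $n\geq 4$ and $2\leq s\leq r$. Loop this decomposition
and apply Theorem~\ref{main} to each factor. The bound is attained because some
$P^{n}(2^{r})$ is a retract of $Y$.
\end{proof}

\section{Deferred proofs}
\label{sec:deferred}

\begin{proof}[Proof of Proposition~\ref{obstruction}]
Let $g$ be admissible of filtration $k\geq 3$, with leading term $f$. By
Lemma~\ref{leading}, $f$ factors through $W_{k}$. If $k$ is not a power of $2$
then~(\ref{Wk}) shows that $f$ has type~(I). Otherwise~(\ref{Wk}) gives
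\[f=\iota\circ\alpha+\tau_{k}\circ\varphi\]
for some maps $\alpha$ and $\varphi\colon X^{\wedge k}\lra P^{km-1}$. The first term
lies in $\cL_{k}$ because $f$ and $\tau_{k}\circ\varphi$ do, so it has type~(I).

Let $b$ be the bottom class of $P^{km-1}$, and define
$c\colon H_{km-2}(X^{\wedge k})\lra\Z/q$ by $\varphi_{\ast}(z)=c(z)b$. If $z$ is
primitive in $\cH$, then
\[g_{\ast}(z)=f_{\ast}(z)=\iota_{\ast}\alpha_{\ast}(z)
   +c(z)\cdot(\tau_{k})_{\ast}(b).\]
Since $g$ is admissible, $c(z)\cdot(\tau_{k})_{\ast}(b)\in\cH^{A}$. So $2c(z)=0$ by
Lemma~\ref{divisible}~(b). Now apply Lemma~\ref{functional}, and use
Lemma~\ref{moorefacts}~(b) to realize the homomorphisms $c_{j}$ and $c'$ by maps
$\psi_{j},\varphi'\colon X^{\wedge k}\lra P^{km-1}$. The difference
\[e=\varphi-\sum_{j}\psi_{j}\circ\Delta_{j}-(q/2)\varphi'\]
is zero on $H_{km-2}(\ )$. Therefore
\[\tau_{k}\circ\varphi=\sum_{j}(\tau_{k}\circ\psi_{j})\circ\Delta_{j}
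   +(q/2)(\tau_{k}\circ\varphi')+\tau_{k}\circ e\]
is a sum of elements of types (II), (III), and (IV).
\end{proof}

One of the terms of type (IV) requires the following theorem. It is due to
James~\cite{J2} when $K$ is a sphere. In general it is the statement that
$\Omega h_{2}\colon\Omega^{2}S^{2j+1}\lra\Omega^{2}S^{4j+1}$ has order
$2$~\cite[\S 4]{C1}.

\begin{theorem}
   \label{James}
   For any $x\colon\Sigma K\lra J(S^{2j})$, the class $h_{2}\circ x$ in
   $[\Sigma K,J(S^{4j})]$ is annihilated by $2$.\qed
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{realize}]
Write $Z=X^{\wedge k}$. Given $f\colon Z\lra G$ and $l\geq 1$, let
$f_{1},\ldots,f_{l}\in[Z^{l},G]$ be the composites of $f$ with the coordinate
projections. The restriction of $\overline{f}$ to $J_{l}(Z)$ corresponds
under~(\ref{mono}) to $f_{1}\cdots f_{l}$. Note that $h_{k}$ maps $J_{N}$ into
$J_{l}(Z)$ for $l=\binom{N}{k}$.

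\medskip\noindent
\textbf{Type (I).} As $\iota$ is multiplicative, $\overline{f}$ lifts through
$\iota$. So $\gamma(f)$ lifts through $\iota$ and is negligible.

\medskip\noindent
\textbf{Type (II).} By Lemma~\ref{shuffle}, $\theta_{j}(f')$ is negligible and has
leading term $f$.

\medskip\noindent
\textbf{Type (III).} We show that $\gamma(f)$ is negligible. We have $2f=0$. Since
$r\geq 2$, the integer $(q/2)^{2}$ is divisible by $q$, and so
$\langle f,f\rangle=(q/2)^{2}\langle f',f'\rangle=0$. Thus the $f_{j}$ commute and
have trivial squares, so $(f_{1}\cdots f_{l})^{2}=1$. By~(\ref{mono}), the square
of $\overline{f}$ is null homotopic on $J_{l}(Z)$. Hence $\gamma(f)^{2}=1$ in
$\cG$.

To check admissibility, let $z$ have weight $w\leq N$ and depth two. If $w<k$ then
$\gamma(f)_{\ast}(z)=0$. If $w=k$ then $\gamma(f)_{\ast}(z)=(q/2)f'_{\ast}(z)$, which
lies in $\cH^{A}$ by Lemma~\ref{divisible}~(a). If $w>k$, then $z$ is a sum of
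images of classes $z_{1}\otimes\cdots\otimes z_{w}\in H_{\ast}(X^{w})$ with each
$z_{j}\in\{u,v\}$. On $X^{w}$ the map $\gamma(f)$ is the product of the
$f\circ\pi_{S}$ with $|S|=k$, and each of these sends reduced homology into
$(q/2)\cH$. Expand the effect of this product on $z_{1}\otimes\cdots\otimes z_{w}$
using the iterated coproduct. A term with two or more factors of positive degree
is divisible by $(q/2)^{2}$, and so is zero. A term with only one such factor is
$f_{\ast}(\pi_{S})_{\ast}(z_{1}\otimes\cdots\otimes z_{w})$, which is zero since
$|S|<w$. So $\gamma(f)_{\ast}(z)=0$.

\medskip\noindent
\textbf{Type (IV).} Apply Lemma~\ref{invisible} with $n=km\geq 12$. Since leading
terms add, it suffices to treat the two cases $f=\tau_{k}\circ i\circ e'$ and
$f=\tau_{k}\circ\wt{\eta}\circ\kappa$. We may take $\kappa\colon Z\lra S^{km}$ to be
the smash product of the pinch maps of the factors.

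Suppose that $f=\tau_{k}\circ i\circ e'$. We show that $\gamma(f)$ is negligible.
The map $f$ is zero in reduced homology, so the same is true of $\overline{f}$ and
$\gamma(f)$. Thus $\gamma(f)$ is admissible. For $j\geq 2$, a $j$-fold Samelson
product of copies of $f$ factors as
\[Z^{\wedge j}\lra S^{j(km-2)}\lra B_{jk}\xrightarrow{\ W_{jk}\ }G.\]
Since $j(km-2)<jkm-2$, every map $S^{j(km-2)}\lra P^{jkm-1}$ is null homotopic. So
by~(\ref{Wk}) this Samelson product lifts through $\iota$. Now consider the
subgroup of $[Z^{l},G]$ generated by $f_{1},\ldots,f_{l}$. It is nilpotent, so its
commutator subgroup is generated by iterated commutators of length at least two
in the $f_{j}$. We have just shown that these lift through $\iota$. As $2f=0$, the
element $(f_{1}\cdots f_{l})^{2}$ lies in the commutator subgroup. It therefore
lifts through $\iota$, and so is unchanged by composition with $\iota\circ\rho$.
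By~(\ref{mono}), the square of $\overline{f}$ on $J_{l}(Z)$ is also unchanged by
composition with $\iota\circ\rho$. Hence $\gamma(f)^{2}$ lifts through $\iota$, and
$\gamma(f)$ is negligible.

Suppose that $f=\tau_{k}\circ\wt{\eta}\circ\kappa$, where $k=2^{s}$. In place of
$\gamma(f)$, let $g$ be the composite
\[J_{N}\xrightarrow{\ J(\kappa)\ }J(S^{m})\xrightarrow{\ h_{2}\ }J(S^{2m})
  \xrightarrow{\ h_{2}\ }\cdots\xrightarrow{\ h_{2}\ }J(S^{km})
  \xrightarrow{\ \overline{\tau_{k}\circ\wt{\eta}}\ }G,\]
in which $h_{2}$ occurs $s$ times. On $X^{N}$ this is a product of maps
$(z_{1},\ldots,z_{N})\mapsto f(z_{j_{1}}\wedge\cdots\wedge z_{j_{k}})$. Those with a
repeated index are null homotopic, so $g$ lies in $\cG$ and has filtration $k$. On
$X^{k}$ the remaining terms correspond to the ways of dividing $k$ letters into
pairs, then dividing the pairs into pairs, and so on. A set with $2j$ elements can
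be divided into pairs in $1\cdot 3\cdots(2j-1)$ ways, so the number of terms is
odd. A permutation of the smash factors has degree $\pm 1$ on $S^{km}$ and
$\wt{\eta}$ has order $2$, so each term equals $f$. Thus the leading term of $g$
is~$f$.

The map $\wt{\eta}$ is zero in reduced homology, so $g$ is too, and $g$ is
admissible. The last $h_{2}$ in the composite is defined on $J(S^{km/2})$, and
$km/2$ is even because $k\geq 4$. By Theorem~\ref{James}, $2(g\circ x)=0$ for every
$x\colon\Sigma K\lra J_{N}$. So $g$ is negligible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lower}]
In this proof homology has $2$-local integer coefficients. Consider the homotopy
fibration sequence
\[\Omega S^{c+1}\xrightarrow{\ \partial\ }F\lra P^{c+1}
  \xrightarrow{\ \kappa\ }S^{c+1}.\]
By Gray's relative James construction~\cite{Gr}, $F$ has one cell in each
dimension divisible by $c$, and the $2c$-cell is attached to $S^{c}$ by $q$ times
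the Whitehead square. As $c$ is odd this attaching map is null homotopic. So the
Hurewicz map $\pi_{2c}(F)\lra H_{2c}(F)\cong\Z_{(2)}$ is onto. The Serre spectral
sequence of the principal fibration $\Omega S^{c+1}\lra F\lra P^{c+1}$ shows that
$\partial_{\ast}$ is multiplication by $\pm q$ on $H_{2c}(\ )$. Since
$\pi_{2c+1}(S^{c+1})$ has no element of Hopf invariant one~\cite{A}, the Hurewicz
image in $H_{2c}(\Omega S^{c+1})$ is divisible by $2$. Therefore the cokernel of
$\partial_{\ast}$ on $\pi_{2c}(\ )$ maps onto $\Z/2q$. This cokernel is a subgroup
of the finite group $\pi_{2c}(P^{c+1})$, which proves the lemma.
\end{proof}

\end{document}
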